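\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}{Question}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Emb}{\mathcal{E}_{p'}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\bF}{\mathbb{F}}
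\newcommand{\bK}{\mathbb{K}}

\begin{document}

\title{Free pro-$p$ subgroups and the length of profinite groups with a specified Sylow subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a pro-$p$ group with no non-abelian free pro-$p$ subgroup. We show that every profinite group with $p$-Sylow subgroup $S$ has a finite normal series, of length bounded in terms of $S$, whose factors are pro-$p$ groups, pro-$p'$ groups and Cartesian products of non-abelian finite simple groups. For any $S$ that admits no such bound, a generic tuple of elements of $S$ is a basis of a free pro-$p$ group. The finite counterpart is a theorem of Hall--Higman type for an arbitrary forbidden section: a finite $p$-soluble group of $p$-length at least $7n$ involves the full unitriangular group of degree $n$ over $\bF_p$.
\end{abstract}

\section{Introduction}

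A Sylow subgroup can impose strong restrictions on the normal structure of the group that contains it. Given a pro-$p$ group $S$, write $\Emb(S)$ for the class of profinite groups $G$ with $p$-Sylow subgroup $S$ and $\rO_{p'}(G)=1$. Reid (\cite{Rei}, Problem 1) asked for a description of this class in terms of $S$. His results concern finitely generated $S$, where a theorem of Tate shows that all groups in $\Emb(S)$ are virtually pro-$p$. For general $S$ this starting point is lost: a non-trivial group in $\Emb(S)$ can even have trivial generalised pro-Fitting subgroup (see \cite{ReiF}). The first task is then to decide whether the groups in $\Emb(S)$ can be built from standard pieces in finitely many steps.

Throughout, subgroups are closed and homomorphisms are continuous. A group \emph{involves} $B$ if $B$ is a quotient of one of its subgroups, and a profinite group is \emph{semisimple} if it is a Cartesian product of non-abelian finite simple groups.

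\begin{defn}\label{lengthdef}
The \emph{generalised $p$-length} $\ell_p(G)$ of a profinite group $G$ is the least $m$ for which there are normal subgroups
\[ 1=G_0\le G_1\le\dots\le G_{2m+1}=G \]
such that each $G_{2i+1}/G_{2i}$ is pro-$p'$ and each $G_{2i}/G_{2i-1}$ is pro-$p$ or semisimple. If there is no such series, set $\ell_p(G)=\infty$.
\end{defn}

For finite $p$-soluble groups this is the usual $p$-length. It is unchanged on factoring out $\rO_{p'}(G)$.

\begin{que}\label{mainque}
Which properties of $S$ force a bound on $\ell_p(G)$ for $G\in\Emb(S)$?
\end{que}

For finite groups this is the subject of the theory begun by Hall and Higman (\cite{HH}). They bounded the $p$-length, for odd $p$, in terms of the exponent or the derived length of $S$. The corresponding results for $p=2$, and bounds under various other hypotheses, came later; see \cite{BG}, \cite{Bry}, \cite{GSS} and the survey \cite{Khu}. Wilson proved that compact torsion groups have a finite series of the above kind (\cite{Wil}), and asked whether every non-trivial law in $S$ bounds the $p$-length (\cite{Kou}, Problem 9.68). Khukhro and Shumyatsky (\cite{KS}) asked the same about the number of semisimple factors, and Fumagalli, Leinen and Puglisi (\cite{FLP}) answered their question for $p=2$.

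We show that it is enough for $S$ to omit a single finite $p$-group. Write $\UT_n(p)$ for the group of upper unitriangular $n\times n$ matrices over $\bF_p$.

\begin{thm}\label{secthm}
Let $G$ be a profinite group whose $p$-Sylow subgroups do not involve $\UT_n(p)$. Then $\ell_p(G)<70n$. If $G$ is pro-($p$-soluble), then $\ell_p(G)<7n$.
\end{thm}

Every finite $p$-group embeds in some $\UT_n(p)$, and there are finite soluble groups of every $p$-length. So Question~\ref{mainque} has a complete answer for properties of finite $p$-groups that pass to sections:

\begin{cor}\label{classcor}
Let $\mcC$ be a class of finite $p$-groups closed under subgroups and quotients. Then $\ell_p$ is bounded on the finite groups with $p$-Sylow subgroups in $\mcC$ if and only if $\mcC$ is not the class of all finite $p$-groups.
\end{cor}

The two questions about laws are the special case in which $\mcC$ lies in a proper variety. In general the groups in $\mcC$ need not have any law in common.

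Our main theorem is an alternative for arbitrary pro-$p$ groups.

\begin{thm}\label{freethm}
Let $S$ be a pro-$p$ group. Then at least one of the following holds:
\begin{enumerate}[(i)]
\item there is an integer $m$ such that $\ell_p(G)\le m$ for every profinite group $G$ with $p$-Sylow subgroup $S$;
\item for every $d\ge1$, the $d$-tuples that form a basis of a free pro-$p$ subgroup of $S$ are a dense $G_\delta$ subset of the Cartesian power $S^d$.
\end{enumerate}
\end{thm}

In case (ii), $S$ involves every countably based pro-$p$ group. Thus (i) holds, for instance, if $S$ is a torsion group, or if a non-trivial pro-$p$ word vanishes on a non-empty open subset of $S^d$. By a theorem of Barnea and Larsen (\cite{BL}), it also holds if $S$ is linear over a local field. No finite generation is needed, and $S$ may contain abstract free subgroups. Once subgroups of $S$ are taken into account, free pro-$p$ groups are exactly the obstruction:

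\begin{cor}\label{charcor}
A pro-$p$ group $S$ has no non-abelian free pro-$p$ subgroup if and only if $\ell_p(G)$ is finite for every profinite group $G$ whose $p$-Sylow subgroups embed in $S$.
\end{cor}

Here are three further consequences. The first extends to infinitely generated $S$ a fact on which much of \cite{Rei} depends.

\begin{cor}\label{appcor}
Let $G$ be a totally disconnected, locally compact group with no non-abelian free pro-$p$ subgroup.
\begin{enumerate}[(i)]
\item If $G$ is profinite and $\rO_{p'}(G)=1$, then $\rC_G(\rF^*(G))\le\rF^*(G)$.
\item If $G$ is a just infinite profinite group with infinite $p$-Sylow subgroups, then $G$ is virtually pro-$p$.
\item If $G$ is compactly generated and topologically simple, and has an infinite pro-$p$ subgroup, then $G$ has an open pro-$p$ subgroup.
\end{enumerate}
\end{cor}

Both theorems follow from a lifting result, Theorem~\ref{liftthm}. To prove it we realise a given module for a free pro-$p$ group, one dimension at a time, inside a module for a finite soluble group. Two facts make this possible. On restriction to a Sylow subgroup, an irreducible module involves a permutation module that retains nearly all of the $p$-length (Proposition~\ref{permprop}). A permutation module in turn involves an affine module (Proposition~\ref{affprop}), whose translations supply the extra dimension. The classification of finite simple groups is used only in Lemma~\ref{outlem}, and is not needed for $p$-soluble groups.

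\section{Preliminaries}

Fix a prime $p$ and put $k=\bF_p$. Modules are finite-dimensional left modules, over $k$ unless otherwise stated. If $G$ acts on a set or module $X$, then $G^X$ denotes the group induced on $X$. A \emph{component} of $G$ is a quasisimple subnormal subgroup. We write $\rE(G)$ for the subgroup generated by the components, $\rF(G)$ for the (pro-)Fitting subgroup, and $\rF^*(G)=\rF(G)\rE(G)$.

\begin{lem}\label{lengthlem}
\begin{enumerate}[(i)]
\item If $G$ is finite and $N\unlhd G$, then $\ell_p(G/N)\le\ell_p(G)\le\ell_p(N)+\ell_p(G/N)$.
\item If $G$ is profinite, then $\ell_p(G)$ is the supremum of $\ell_p$ on the finite quotients of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The classes of finite $p$-groups, $p'$-groups and semisimple groups are closed under quotients, normal subgroups and subdirect products. This gives the first inequality. It also allows a series for $N$ to be replaced, from the top down, by the series of the corresponding residuals. These are characteristic in $N$, and the second inequality follows.

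(ii) A series for $G$ passes to quotients. Conversely, suppose $\ell_p\le m$ on all finite quotients. For each finite quotient take the set of series of length $2m+1$ as in Definition~\ref{lengthdef}, with each factor labelled by its type. These non-empty finite sets form an inverse system. A point of its limit gives a series for $G$, because a surjective inverse limit of finite semisimple groups is semisimple (see \cite{RZ}, \S8.2).
\end{proof}

For finite $p$-soluble groups, $\ell_p$ does not increase on passing to subgroups, and its value on a subdirect product is its maximum on the factors. We also need two standard facts.

\begin{lem}\label{standlem}
Let $G$ be a finite soluble group.
\begin{enumerate}[(i)]
\item If $N\unlhd G$ and $\ell_p(N^V)\le m$ for every $p$-chief factor $V$ of $G$, where $m\ge0$, then $\ell_p(N)\le m+1$.
\item If $\ell_p(G)\ge2$, then $G$ has a quotient $V\rtimes L$, where $V$ is a faithful irreducible $kL$-module and $\ell_p(L)=\ell_p(G)-1$. Moreover $\rO_{p'}(L)\ne1$.
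\end{enumerate}
\end{lem}

\begin{proof}
For (i), the centralisers of the $p$-chief factors intersect in $\rO_{p',p}(G)$ (\cite{Hup}, VI.5.4). For (ii), take a smallest quotient with the same $p$-length and apply \cite{Hup}, VI.6.9. The last assertion holds because $L\ne1$ and $\rO_p(L)=1$.
\end{proof}

\begin{defn}
Given modules $X$ and $M$ for a group $G$, write $X\preceq M$ if $X$ is isomorphic to a quotient of a submodule of $M$. If $G$ is finite, write $X\preceq_p M$ if $X\preceq M$ holds on restriction to a $p$-Sylow subgroup, and hence on restriction to every $p$-subgroup.
\end{defn}

Both relations are transitive. Both are preserved by induction from a subgroup of a finite group; for $\preceq_p$ this follows from Mackey's formula.

The next lemma is well known; for odd $p$ it is a special case of a theorem of Gluck (\cite{Glu}).

\begin{lem}\label{colourlem}
Let $S$ be a finite $p$-group acting on a finite set $I$. Put $b=3$ if $p=2$ and $b=2$ otherwise. Then there is a function $I\to\{1,\dots,b\}$ whose stabiliser in $S$ acts trivially on $I$.
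\end{lem}

\begin{proof}
The orbits can be treated separately, so it suffices to consider the $m$-fold iterated wreath product of $C_p$ on $p^m$ points. We claim that this has at least $b$ regular orbits on functions. This is clear for $m=0$. Given representatives of $b$ regular orbits for $m$, place one of them on each of the $p$ maximal blocks for $m+1$, not using the same one on every block. This yields $(b^p-b)/p\ge b$ regular orbits.
\end{proof}

\section{Primitive soluble linear groups}

In this section $\bF$ is either $k$ or its algebraic closure $\overline{k}$, the group $H$ is finite and soluble, and $W$ is a faithful \emph{primitive} $\bF H$-module, that is, an irreducible module not induced from a proper subgroup. We begin with the part of Suprunenko's structure theory (\cite{Sup}) that we need.

Let $Z$ be a maximal abelian normal subgroup of $H$ and let $C=\rC_H(Z)$. By Clifford's theorem $W$ is homogeneous for $Z$, so the $\bF$-span $\bK$ of $Z$ in $\End(W)$ is a field. The group $H$ acts semilinearly on $W$ over $\bK$, and $C$ is the subgroup that acts linearly. Choose $E\unlhd H$ maximal such that $Z\le E\le C$ and $U=E/Z$ is abelian. An \emph{orthogonal decomposition} of a subgroup of $U$ is a direct decomposition into non-trivial factors whose preimages in $E$ commute with one another.

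\begin{lem}\label{primlem}
\begin{enumerate}[(i)]
\item $E$ is a $p'$-group, commutation defines a non-degenerate pairing $U\times U\to Z$, and every $p$-subgroup of $C$ acts faithfully on $U$.
\item Let $U=U_1\times\dots\times U_r$ be an orthogonal decomposition, and let $\mcA_i$ be the $\bK$-span of the preimage of $U_i$. Then $W=W_1\otimes\dots\otimes W_r\otimes W_0$ over $\bK$, where $\mcA_i=\End_{\bK}(W_i)$ and $(\dim W_i)^2=|U_i|$ for $1\le i\le r$.
\item Let $A\cong C_p\times C_p$ act faithfully on a subgroup $Y$ of $U$, preserving the pairing. For $D<A$ of order $p$ put $Y_D=[\rC_Y(D),A]$. Then $Y=\rC_Y(A)\times\prod_D Y_D$ is an orthogonal decomposition once trivial factors are omitted, and at least two of the $Y_D$ are non-trivial.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The group $E$ is nilpotent and $\rO_p(H)=1$, so $E$ is a $p'$-group. The maximality of $Z$ gives $\rZ(E)=Z$, which is non-degeneracy. Also $\rC_C(E)=Z$, since otherwise $E$ could be enlarged by a minimal normal subgroup of $H/Z$ inside $\rC_C(E)/Z$. A $p$-element that centralises both $Z$ and $U$ centralises $E$ by coprime action, so it is trivial.

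(ii) Let $E_i$ be the preimage of $U_i$. Coset representatives for $Z$ in $E_i$ span $\mcA_i$, and are eigenvectors for conjugation by $E_i$ with distinct characters. Hence they form a basis, the centre of $\mcA_i$ is $\bK$, and every non-zero ideal contains one of them. As they are units, $\mcA_i$ is central simple. Since $\bK$ is finite or algebraically closed, $\mcA_i$ is a matrix algebra. These matrix algebras commute, which gives the tensor decomposition.

(iii) The direct decomposition is standard coprime action. If $D'\ne D$ then $Y_{D'}\le[Y,D]$, which is orthogonal to $\rC_Y(D)$; this proves orthogonality. If $Y_{D'}=1$ for all $D'\ne D$, then $D$ acts trivially, contrary to hypothesis.
\end{proof}

A group $A$ acts \emph{quadratically} on a module if $(x-1)(y-1)$ acts as zero for all $x,y\in A$.

\begin{lem}\label{quadlem}
Suppose $\bF=\overline{k}$. Then a $p$-subgroup $A$ of $H$ that acts quadratically on $W$ has order at most $p$.
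\end{lem}

\begin{proof}
The map $x\mapsto x-1$ embeds $A$ in the additive group of $\End(W)$, so it suffices to exclude $A\cong C_p\times C_p$. Here $C=H$. By Lemma~\ref{primlem}, there are generators $x,y$ of $A$ and an $A$-invariant orthogonal decomposition with factors $U_1,U_2$, each normalised by $A$, such that $x$ centralises $U_2$ but not $U_1$, and $y$ centralises $U_1$ but not $U_2$. By coprime action $x$ centralises $\mcA_2$ and $y$ centralises $\mcA_1$.

Write $W=W_1\otimes W_2\otimes W'$. By the Skolem--Noether theorem,
\[ x=x_1\otimes1\otimes x',\qquad y=1\otimes y_2\otimes y', \]
with $x_1$ and $y_2$ non-scalar. After rescaling, $x_1^p=y_2^p=1$. Then $x'$ and $y'$ commute and have order dividing $p$, so they fix some $w\ne0$. On $W_1\otimes W_2\otimes w$, the operator $(x-1)(y-1)$ acts as $(x_1-1)\otimes(y_2-1)\ne0$, a contradiction.
\end{proof}

\begin{prop}\label{regprop}
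Suppose $\bF=k$, and let $S$ be a $p$-Sylow subgroup of $H$. Then $S$ has a metabelian normal subgroup $K$ such that $k[S/K]\preceq W$ as $S$-modules.
\end{prop}

\begin{proof}
Choose an orthogonal decomposition $U=U_1\times\dots\times U_r$ whose factors are permuted by $S$, with $r$ as large as possible ($r=0$ if $U=1$). Let $S_i$ be the stabiliser of $U_i$ in $S$, let $K_1$ be the kernel of the action of $S$ on $\{1,\dots,r\}$, and put $K=K_1\cap C$.

\emph{(i) $K$ is metabelian.}

Since $K$ is faithful on $U$, it suffices to consider each $K^{U_i}$. Let $B$ be maximal among the abelian subgroups of $K^{U_i}$ that are normal in the $p$-group $S_i^{U_i}$. Then $B$ is its own centraliser in $K^{U_i}$. If $B$ is not cyclic, it contains a subgroup $A\cong C_p\times C_p$ that is normal in $S_i^{U_i}$. Lemma~\ref{primlem}(iii) then gives a proper orthogonal decomposition of $U_i$ whose factors are permuted by $S_i$. Transporting it around the $S$-orbit of $U_i$ contradicts the choice of $r$. So $B$ is cyclic, and $K^{U_i}/B$ embeds in the abelian group $\Aut(B)$.

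\emph{(ii) $\Ind_{K_1}^S Y\preceq W$ for some non-zero $\bK$-space $Y$ on which $K_1$ acts semilinearly.}

Use the notation of Lemma~\ref{primlem}(ii) and put $d_i=\dim_{\bK}W_i$. Maximal chains of right ideals in $\mcA_i$ correspond to complete flags in $W_i$, so their number is congruent to $1$ modulo $p$. Hence $S_i$, acting on the ring $\mcA_i$ by conjugation, fixes such a chain. Making one choice in each orbit, we obtain maximal chains
\[ 0=I_{i,0}<I_{i,1}<\dots<I_{i,d_i}=\mcA_i \]
with $sI_{i,j}s^{-1}=I_{s(i),j}$ for all $s\in S$. For an integer-valued function $f$ on $\{1,\dots,r\}$ with $1\le f(i)\le d_i$, put
\[ |f|=\sum_i f(i),\qquad W(f)=\bigcap_i I_{i,f(i)}W. \]
Then $sW(f)=W(f\circ s^{-1})$, so $M_t=\sum_{|f|\le t}W(f)$ is $S$-invariant for each integer $t$.

Choose a basis $e_{i,1},\dots,e_{i,d_i}$ of $W_i$ adapted to its flag. Then $W(f)$ is the direct sum of the spaces $e_{1,g(1)}\otimes\dots\otimes e_{r,g(r)}\otimes W_0$ over the functions $g\le f$. It follows that $M_t/M_{t-1}$ is the direct sum of the images of the $W(f)$ with $|f|=t$. These images are non-zero and are permuted by $S$.

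Each $d_i$ is greater than $1$ and coprime to $p$. So by Lemma~\ref{colourlem} we can choose $f$ with stabiliser $K_1$. Take $Y$ to be the image of $W(f)$ in $M_{|f|}/M_{|f|-1}$.

\emph{(iii) $k[S/K]\preceq W$.}

The $p$-group $K_1$ fixes some non-zero $y\in Y$. As a $kK_1$-module, $\bK y$ is isomorphic to $\bK$, on which $K_1/K$ acts faithfully by field automorphisms. By the normal basis theorem it contains $k[K_1/K]$. Now induce to $S$.
\end{proof}

\section{Abelian normal subgroups of a Sylow subgroup}

We must show that little $p$-length is lost on factoring out the normal closure of the subgroup $K$ in Proposition~\ref{regprop}. For $p\ge5$, Hall and Higman (\cite{HH}) showed that abelian normal subgroups of a $p$-Sylow subgroup of a $p$-soluble group $G$ lie in $\rO_{p',p}(G)$. The following argument works for all primes; compare \cite{BG} and \cite{Bry} for $p=2$.

\begin{lem}\label{twolem}
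Let $G$ be a soluble permutation group on a finite set $\Omega$, and let $K$ be a normal subgroup of a $2$-Sylow subgroup $S$. Suppose all $K$-orbits have size at most $2$, and let $N$ be the normal closure of $K$ in $G$. Then $\ell_2(N^V)\le1$ for every $2$-chief factor $V$ of $G$.
\end{lem}

\begin{proof}
Write $V=A/B$. By the Frattini argument, $\rN_G(S\cap A)$ induces the same group on $V$ as $G$ does. It also contains $S$, so we may assume that $V$ is a chief factor inside $\rO_2(G)$. For such factors we use induction on $|\Omega|$.

By the Jordan--H\"older theorem we may assume $G$ is transitive. Let $\Delta$ be a minimal block of size greater than $1$, possibly $\Omega$ itself, and let $P$ be the kernel of the action of $\rO_2(G)$ on the translates of $\Delta$. By induction we may assume $V$ is a chief factor inside $P$. Then $P^\Delta$ is a non-trivial normal $2$-subgroup of a primitive group, so it is elementary abelian and regular. Write $P_{(\Delta)}$ for the kernel of $P$ on $\Delta$.

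Let $x\in K$, so that $[P,x]\le K\cap P$. If $x\Delta\ne\Delta$, then the $K$-orbit of each $\omega\in\Delta$ is $\{\omega,x\omega\}$, so $K\cap P\le P_{(\Delta)}$. If $x\Delta=\Delta$, then $[P,x]^\Delta$ is semiregular with orbits of size at most $2$. In both cases $x$ normalises $P_{(\Delta)}$, and $x-1$ has rank at most $1$ on $P/P_{(\Delta)}$. This applies to every translate of $\Delta$, and hence also to every $G$-conjugate of $x$.

Now $P$ embeds in the product of the $N$-modules $P/P_{(g\Delta)}$, and $V$ is completely reducible for $N$. It therefore suffices to show that a non-trivial soluble irreducible group $J\le\GL(Y)$ over $\bF_2$, generated by transvections, has $2$-length at most $1$.

Let $R$ be a minimal normal subgroup of $J$. It is abelian of odd order and $\rC_Y(R)=0$. Let $x\in J$ be a transvection. Then $R$ does not centralise $x$, since it does not fix the non-zero vector of $[Y,x]$. So $R$ contains an element $z=[a,x]\ne1$, which is a product of two transvections. We have $Y=[Y,z]\oplus\rC_Y(z)$, where $[Y,z]$ has dimension $2$ and is a homogeneous component for $R$. Every transvection in $J$ fixes a non-zero vector of this component, and so stabilises it. Hence $\dim Y=2$ and $J\le\GL_2(2)\cong\mathrm{Sym}(3)$.
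\end{proof}

\begin{prop}\label{abprop}
Let $G$ be a finite soluble group with $p$-Sylow subgroup $S$, let $K\unlhd S$, and let $N$ be the normal closure of $K$ in $G$. If $K$ is abelian then $\ell_p(N)\le3$, and if $K$ is metabelian then $\ell_p(N)\le6$.
\end{prop}

\begin{proof}
The second assertion follows by applying the first to $K'$, and then to $K$ modulo the normal closure of $K'$. Suppose $K$ is abelian. Then $K$ acts quadratically on every $p$-chief factor $V$ of $G$, and $V\otimes\overline{k}$ is completely reducible. By Lemma~\ref{standlem}(i), it suffices to prove that $\ell_p(N)\le2$ when $G$ has a faithful irreducible $\overline{k}G$-module $M$ on which $K$ acts quadratically.

Write $M=\bigoplus_{\omega\in\Omega}W_\omega$, where $G$ permutes the summands and each is primitive for its stabiliser. Let $D$ be the kernel of $G$ on $\Omega$. For a $K$-orbit $\Gamma$ on $\Omega$ put $M_\Gamma=\bigoplus_{\omega\in\Gamma}W_\omega$. We claim that $K$ induces a group of order at most $p$ on $M_\Gamma$.

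If $|\Gamma|=1$ this is Lemma~\ref{quadlem}. Otherwise take $\omega\in\Gamma$ and $x\in K$ with $x\omega\ne\omega$. For $y\in K$ and $0\ne w\in W_\omega$ we have
\[ yxw-yw-xw+w=0. \]
The vectors $w,xw,yw$ therefore cannot lie in three different summands. So $\Gamma=\{\omega,x\omega\}$ and $p=2$. If $y$ fixes $\omega$, the same equation gives $yw=w$ and $yxw=xw$. This proves the claim.

The $p$-group $S\cap D$ normalises $K$ and each $M_\Gamma$, so the claim gives $[K,S\cap D]=1$. Consequently $K$, and hence $N$, centralises every $p$-chief factor of $G$ inside $D$. If $p$ is odd then $N\le D$, so $N$ also centralises those above $D$. If $p=2$, then $\ell_2(N^V)\le1$ for each $2$-chief factor $V$ above $D$, by Lemma~\ref{twolem}. In either case Lemma~\ref{standlem}(i) gives $\ell_p(N)\le2$.
\end{proof}

\section{Permutation modules and affine modules}

\begin{prop}\label{permprop}
Let $G$ be a finite soluble group and let $M$ be an irreducible $kG$-module. Then there is a finite $G$-set $\Omega$ such that $k\Omega\preceq_p M$ and $\ell_p(G^\Omega)\ge\ell_p(G^M)-6$.
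\end{prop}

\begin{proof}
Write $M=\Ind_H^G W$ with $W$ primitive. Apply Proposition~\ref{regprop} to $\overline{H}=H^W$, obtaining $K\unlhd S\le\overline{H}$. Let $\overline{J}$ be the product of the normal closure of $K$ in $\overline{H}$ with a Hall $p'$-subgroup of $\overline{H}$, and let $J$ be its preimage in $H$. Then $\ell_p(\overline{J})\le6$ by Proposition~\ref{abprop}.

Since $\overline{H}=S\overline{J}$ and $K\le\overline{J}$, the $S$-module $k[\overline{H}/\overline{J}]$ is a quotient of $k[S/K]$. Hence $k[H/J]\preceq_p W$. Inducing, we get $k\Omega\preceq_p M$ for $\Omega=G/J$.

The kernel $D$ of $G$ on $\Omega$ stabilises each summand $gW$ of $M$, and induces on it a group isomorphic to a subgroup of $\overline{J}$. So $\ell_p(D^M)\le6$, and $\ell_p(G^M)\le6+\ell_p(G/D)$.
\end{proof}

\begin{defn}
Let $V$ be a $kL$-module. The \emph{affine module} $\widehat{V}$ for $V\rtimes L$ is the space $V\oplus k$, with action $(v,l)(w,a)=(lw+av,a)$.
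\end{defn}

\begin{prop}\label{affprop}
Let $G$ be a finite soluble group acting on a finite set $\Omega$ with kernel $D$. Let $\theta:G\to V\rtimes L$ be a surjective homomorphism, where $V$ is an irreducible $kL$-module on which $\rO_{p'}(L)$ acts non-trivially. Suppose $V\not\le\theta(D)$. Then there is $G_1\le G$ such that $\theta(G_1)=V\rtimes L$ and $\widehat{V}\preceq k\Omega$ as $G_1$-modules.
\end{prop}

\begin{proof}
We may assume that no proper subgroup of $G$ maps onto $V\rtimes L$. Then $\ker\theta\le\Phi(G)$, so $\theta^{-1}(V)$ is nilpotent. Its $p$-Sylow subgroup $P_0$ is normal in $G$, and has a complement $Q$ of $p'$-order in $\theta^{-1}(V\rO_{p'}(L))$. After conjugation we have $\theta(Q)=\rO_{p'}(L)$.

Put $P=[P_0,Q]$ and $J=\rN_G(Q)$. The Frattini argument and coprime action give
\[ P\unlhd G,\qquad P=[P,Q],\qquad G=PJ. \]
Since $\rC_V(\rO_{p'}(L))=0$, we have $\theta(P)=V$ and $\theta(J)=L$.

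\emph{(i) We may assume $P$ is elementary abelian and faithful on $\Omega$.}

The group $P$ acts non-trivially on $\Omega$, since $V\not\le\theta(D)$. It therefore acts non-trivially on the $G$-set $\Omega'$ of $\Phi(P)$-orbits, since $P=\Phi(P)P_\omega$ would imply $P=P_\omega$. Let $P_1<P$ be the kernel of $P$ on $\Omega'$, a normal subgroup of $G$ containing $\Phi(P)$. If $\theta(P_1)\ne1$, then $\theta(P_1)=V$, so $G=P_1J$ by minimality. But then $P=[P,Q]\le P_1$, which is false. So $\theta$ factors through $G/P_1$. As $k\Omega'$ is a quotient of $k\Omega$, we may replace $G$ by $G/P_1$ and $\Omega$ by $\Omega'$.

\emph{(ii) Construction of the affine module.}

Let $I$ be the augmentation ideal of $kP$. Put $M=k\Omega/I^2k\Omega$ and $M_1=IM$. Then $M/M_1$ is the permutation module on the set of $P$-orbits. The sum of its basis elements is fixed by $G$, and by averaging it has a preimage $u\in M$ fixed by $Q$. Define
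\[ \delta:P\to M_1,\qquad \delta(x)=(x-1)u. \]
This is a homomorphism, because $I^2M=0$. It is $G$-equivariant, because $gu-u\in M_1$ for all $g\in G$ and $IM_1=0$. For an orbit $\Gamma=P\omega$, the map $x\mapsto(x-1)\omega$ induces an isomorphism $P/P_\omega\cong Ik\Gamma/I^2k\Gamma$. These maps are the coordinates of $\delta$, so $\delta$ is injective.

Since $P$ acts trivially on $M_1$ and $G=PJ$, the decomposition $M_1=\rC_{M_1}(Q)\oplus[M_1,Q]$ is $G$-invariant. We have $\delta(P)\le[M_1,Q]$. On the other hand, for $j\in J$ the vector $ju-u$ lies in $\rC_{M_1}(Q)$. Thus in $M/\rC_{M_1}(Q)$ the image of $\delta(P)\oplus ku$ is a submodule of the same dimension, on which
\[ xj\,\bigl(\delta(y)+au\bigr)=\delta(jyj^{-1})+a\,\delta(x)+au\qquad(x,y\in P,\ j\in J,\ a\in k). \]
Its quotient by $\delta(P\cap\ker\theta)$ is $\widehat{V}$.
\end{proof}

Let $F$ be a free pro-$p$ group of finite rank. A homomorphism from $F$ to a finite group lifts along any surjection of finite groups: one lifts the images of a basis to a $p$-Sylow subgroup of the preimage of the image. Given $\psi:F\to G$ and a $G$-module $M$, write $\psi^*M$ for the resulting $F$-module.

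\begin{prop}\label{indprop}
Let $G$ be a finite soluble group, let $\pi:G\to T$ be a surjective homomorphism onto a $p$-group, and let $M$ be an irreducible $kG$-module with $\ell_p(G^M)\ge7n-6$, where $n\ge1$. Let $\phi:F\to T$ be a homomorphism and let $X$ be a continuous $F$-module of dimension $n$. Then there is $\psi:F\to G$ such that $\pi\psi=\phi$ and $X\preceq\psi^*M$.
\end{prop}

\begin{proof}
We use induction on $n$. All composition factors of an $F$-module are trivial, so for $n=1$ any lift of $\phi$ will do. Let $n\ge2$, and let $X_0$ be a submodule of $X$ of codimension $1$.

By Proposition~\ref{permprop} there is a $G$-set $\Omega$ with $k\Omega\preceq_p M$ and $\ell_p(G^\Omega)\ge7n-12\ge2$. Let $V\rtimes L_0$ be a quotient of $G^\Omega$ as in Lemma~\ref{standlem}(ii), so that $\ell_p(L_0)\ge7(n-1)-6$. Together with $\pi$, this gives a homomorphism
\[ \theta:G\to(V\rtimes L_0)\times T. \]
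Its image contains $\theta(\rO^p(G))=\rO^p(V\rtimes L_0)\times1$, and hence contains $\rO_{p'}(L_0)$ and $V=[V,\rO_{p'}(L_0)]$. So $\theta(G)=V\rtimes L$, where $L\le L_0\times T$ projects onto both factors and contains $\rO_{p'}(L_0)$. The kernel of $G$ on $\Omega$ maps into $1\times T$. Proposition~\ref{affprop} now gives $G_1\le G$ with $\theta(G_1)=V\rtimes L$ and $\widehat{V}\preceq k\Omega$ as $G_1$-modules.

Apply the inductive hypothesis to $L\to T$, the module $V$ and $X_0$. We obtain a lift $\psi_0:F\to L$ of $\phi$ and submodules $V_0\le V_1$ of $\psi_0^*V$ with $V_1/V_0\cong X_0$. Fix such an isomorphism and a vector $e\in X\setminus X_0$. For each basis element $f_i$ of $F$, choose $v_i\in V_1$ representing $(f_i-1)e\in X_0$. The elements $(v_i,\psi_0(f_i))$ lie in the $p$-group $V_1\rtimes\psi_0(F)$, so they define a homomorphism $\psi_1:F\to V\rtimes L$. By construction $V_1\oplus k$ is a submodule of $\psi_1^*\widehat{V}$, and its quotient by $V_0$ is isomorphic to $X$, with $(0,1)$ mapping to $e$.

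Lift $\psi_1$ to $\psi:F\to G_1$. Then $\pi\psi=\phi$. Since $\psi(F)$ is a $p$-group,
\[ X\preceq\psi^*\widehat{V}\preceq\psi^*k\Omega\preceq\psi^*M. \qedhere \]
\end{proof}

\section{Reduction to soluble groups}

All groups in this section, other than $F$, are finite. The method of taking Sylow normalisers for alternating primes comes from \cite{KS}. We need a version that also keeps track of $G/\rO^p(G)$.

\begin{defn}
Say $H\le G$ is \emph{full} if $H\rO^p(G)=G$. Let $\alpha(G)$ and $\beta(G)$ be the maxima of $\ell_p(H)$ and $\ell_p(H/\rO_p(H))$ respectively, as $H$ ranges over the full soluble subgroups of $G$.

Let $\rR(G)=\rF(G)K$, where $K$ is the group of elements of $\rC_G(\rF(G))$ that normalise every component of $G$.
\end{defn}

The soluble residual $H^{(\infty)}$ of a group $H$ has a soluble supplement $H_1$, since a minimal supplement meets it inside $\Phi(H_1)$. If $H$ is full then so is $H_1$, as $H^{(\infty)}\le\rO^p(G)$. It follows that $\alpha$ and $\beta$ do not increase on passing to quotients.

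\begin{lem}\label{outlem}
We have $\ell_p(\rR(G))\le5$, and $\ell_p(\rR(G))\le4$ if $\rO_p(G)=1$.
\end{lem}

\begin{proof}
The automorphism group of a component $L$ acts faithfully on $L/\rZ(L)$ (\cite{Rei}, Lemma 3.6). So the kernel of $K\to\prod_L\Out(L/\rZ(L))$ lies in $\rE(G)\rC_G(\rF^*(G))\le\rF^*(G)$. The outer automorphism group of a non-abelian finite simple group is soluble of derived length at most $3$ (see \cite{GLS}, Theorems 2.5.12 and 7.1.1). Hence $\ell_p(\rR(G)/\rF^*(G))\le3$. Finally, $\rF^*(G)/\rF(G)$ is semisimple and $\rF(G)$ is nilpotent.
\end{proof}

\begin{lem}\label{steplem}
\begin{enumerate}[(i)]
\item If $\rO_{p'}(G)=1$ and $G\ne1$, then $\alpha(G)\ge1+\beta(G/\rR(G))$.
\item If $\rO_p(G)=1$, then $\beta(G)\ge\alpha(G/\rR(G))$.
\item If $\rO_p(G)=1$ and $G$ is $p$-soluble, then $\beta(G)\ge\alpha(G/\rO_{p'}(G))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma=\{p\}$ in case (i) and $\sigma=p'$ in case (ii), so that $\rO_{\sigma'}(G)=1$. For each component $L$ there is then a prime in $\sigma$ dividing $|L/\rZ(L)|$. Choose one, depending only on the isomorphism type of $L$, and let $X_L$ be a Sylow subgroup of $L$ for that prime. Put $X=\rF(G)\prod_L X_L$, a nilpotent $\sigma$-group. An element centralising $X_L$ normalises $L$, so $\rC_G(X)\le\rR(G)$.

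Let $H/\rR(G)$ be a full soluble subgroup of $G/\rR(G)$. The Frattini argument gives $H=\rE(G)\rN_H(X)$. Let $H_1$ be the product of $X$ with a soluble supplement to the soluble residual in $\rN_H(X)$. Then $H_1$ is soluble and $H=H^{(\infty)}H_1$. So $H_1$ is full and maps onto $H/\rR(G)$. Since $\rO_{\sigma'}(H_1)$ centralises $X$, in fact $H_1/\rO_{\sigma'}(H_1)$ maps onto $H/\rR(G)$. This proves (ii). In case (i), $X$ is a non-trivial $p$-group, so $\ell_p(H_1)=1+\ell_p(H_1/\rO_{p',p}(H_1))$. The last quotient maps onto $H/\rR(G)$ modulo its $p$-core, which proves (i).

(iii) Put $Y=\rO_{p'}(G)$, so that $\rC_G(Y)\le Y$; we may assume $Y\ne1$. Let $H/Y$ be a full soluble subgroup of $G/Y$. For each prime $q$ dividing $|Y|$, the Frattini argument gives, as above, a full soluble subgroup $H_q$ with $H_qY=H$ that has a $q$-Sylow subgroup of $Y$ as a normal subgroup. Put $D_q=\rO_p(H_q)Y\unlhd H$. For every $q$, a $p$-Sylow subgroup of $\bigcap_q D_q$ is conjugate into $\rO_p(H_q)$, and so centralises a $q$-Sylow subgroup of $Y$. It therefore centralises $Y$, and is trivial. Thus $\bigcap_q D_q=Y$, and $\ell_p(H/D_q)=\ell_p(H/Y)$ for some $q$. As $H/D_q$ is a quotient of $H_q/\rO_p(H_q)$, the result follows.
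\end{proof}

\begin{prop}\label{solprop}
We have $\ell_p(G)\le10\,\alpha(G)$. If $G$ is $p$-soluble, then $\ell_p(G)=\alpha(G)$.
\end{prop}

\begin{proof}
We use induction on $|G|$, and may assume that $p$ divides $|G|$. Put
\[ G_1=G/\rO_{p'}(G),\quad G_2=G_1/\rR(G_1),\quad G_3=G_2/\rO_p(G_2),\quad G_4=G_3/\rR(G_3). \]
By Lemma~\ref{steplem},
\[ \alpha(G)\ge\alpha(G_1)\ge1+\beta(G_2)\ge1+\beta(G_3)\ge1+\alpha(G_4). \]
By Lemmas~\ref{lengthlem} and~\ref{outlem}, $\ell_p(G)\le5+1+4+\ell_p(G_4)$. This proves the first assertion.

If $G$ is $p$-soluble, then $\rR(G_1)=\rO_p(G_1)$, so $\rO_p(G_2)=1$. Put $G_5=G_2/\rO_{p'}(G_2)$. Then $\alpha(G)\ge1+\alpha(G_5)$ by parts (i) and (iii) of Lemma~\ref{steplem}, while $\ell_p(G)=1+\ell_p(G_5)$. So $\alpha(G)\ge\ell_p(G)$, and the reverse inequality is clear.
\end{proof}

\begin{thm}\label{liftthm}
Let $G$ be a finite group with $p$-Sylow subgroup $S$, and let $N\unlhd G$ with $G=SN$. Suppose that $\ell_p(G)\ge70n$, or that $G$ is $p$-soluble and $\ell_p(G)\ge7n$. Let $F$ be a free pro-$p$ group of finite rank, and let $\phi:F\to S$ and $\rho:F\to\UT_n(p)$ be homomorphisms. Then there is a homomorphism $\psi:F\to S$ that agrees with $\phi$ modulo $N$ and satisfies $\ker\psi\le\ker\rho$.
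\end{thm}

\begin{proof}
By Proposition~\ref{solprop}, $G$ has a full soluble subgroup $H$ with $\ell_p(H)\ge7n$. It maps onto $T=G/N$. By Lemma~\ref{standlem}(i), it has an irreducible module $M$ with $\ell_p(H^M)\ge7n-1$. Apply Proposition~\ref{indprop} with $X=\rho^*k^n$. This gives $\psi:F\to H$, agreeing with $\phi$ modulo $N$, such that $X\preceq\psi^*M$. In particular $\ker\psi\le\ker\rho$. Since $G=SN$, conjugation by a suitable element of $N$ moves $\psi(F)$ into $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{secthm}]
By Lemma~\ref{lengthlem}(ii) we may assume $G$ is finite. If the stated bound fails, apply Theorem~\ref{liftthm} with $N=G$ and $\rho$ surjective. Then $\UT_n(p)$ is a quotient of $\psi(F)\le S$, a contradiction.
\end{proof}

\section{Free pro-$p$ subgroups}

\begin{proof}[Proof of Theorem~\ref{freethm}]
Suppose (i) fails. Let $F$ be the free pro-$p$ group on $f_1,\dots,f_d$, and identify $S^d$ with the space of homomorphisms $F\to S$. For each open normal subgroup $R$ of $F$, put
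\[ \mcU_R=\{\psi\in S^d\mid\ker\psi\le R\}. \]
There are countably many such $R$, and $\bigcap_R\mcU_R$ is the set of injective homomorphisms. As $S^d$ is compact Hausdorff, by Baire's theorem it suffices to show that each $\mcU_R$ is open and dense.

If $\psi\in\mcU_R$, then by compactness $\psi^{-1}(S_0)\le R$ for some open normal subgroup $S_0$ of $S$. Every homomorphism that agrees with $\psi$ modulo $S_0$ then lies in $\mcU_R$. So $\mcU_R$ is open.

For density, fix $\phi\in S^d$ and an open normal subgroup $S_0$ of $S$, of index $p^t$. Choose $n$ and $\rho:F\to\UT_n(p)$ with kernel $R$. By Lemma~\ref{lengthlem}(ii), there are a profinite group $G$ with $p$-Sylow subgroup $S$ and an open normal subgroup $N_0$ such that $\ell_p(G/N_0)\ge70n(t+1)$. Cutting a shortest series for $G/N_0$ into $t+1$ pieces, and using Lemma~\ref{lengthlem}(i), we obtain normal subgroups
\[ N_0\le N_1\le\dots\le N_{t+1}=G\qquad\text{with}\qquad\ell_p(N_{i+1}/N_i)\ge70n. \]
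The ascending chain of subgroups $S_0(S\cap N_i)$ has at most $t$ strict inclusions. So for some $i$ we have
\begin{equation}\label{covereq}
S\cap N_{i+1}\le S_0(S\cap N_i).
\end{equation}

The group $SN_{i+1}/N_i$ has generalised $p$-length at least $70n$, since a series for it restricts to one for its normal subgroup $N_{i+1}/N_i$. Apply Theorem~\ref{liftthm} to this group and normal subgroup. We obtain elements $s_j\in S\cap N_{i+1}$ such that the homomorphism $f_j\mapsto\phi(f_j)s_jN_i$ has kernel contained in $R$. By (\ref{covereq}), we can take each $s_j$ in $S_0$ without changing it modulo $N_i$. The homomorphism $F\to S$ given by $f_j\mapsto\phi(f_j)s_j$ then lies in $\mcU_R$ and agrees with $\phi$ modulo $S_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{charcor}]
If $S$ has no non-abelian free pro-$p$ subgroup, apply Theorem~\ref{freethm} to the subgroups of $S$. For the converse, let $G$ be the free prosoluble group of countably infinite rank. Every finite soluble group is a quotient of $G$, so $\ell_p(G)=\infty$. Since $G$ is projective, its $p$-Sylow subgroups are free pro-$p$ groups. They are countably based, so they embed in every non-abelian free pro-$p$ group (see \cite{RZ}, Chapters 7 and 8).
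\end{proof}

\begin{proof}[Proof of Corollary~\ref{appcor}]
By Theorem~\ref{freethm}, every compact subgroup of $G$ has finite generalised $p$-length.

(i) Put $C=\rC_G(\rF^*(G))$ and $Z=C\cap\rF^*(G)$. Then $Z$ is central in $C$, and is pro-$p$ because $\rO_{p'}(G)=1$. Suppose $C>Z$. Intersecting $C/Z$ with a series for $G/Z$, we find $A\unlhd G$ with $Z<A\le C$ such that $A/Z$ is pro-$p$, pro-$p'$ or semisimple. In the first case $A\le\rO_p(G)\cap C\le Z$. In the second, $A=Z\times\rO_{p'}(A)=Z$ by the Schur--Zassenhaus theorem. In the third, let $L/Z$ be a simple factor; then $L'$ is a component of $G$ that lies in $C$, and hence in the abelian group $Z$. Each case is a contradiction.

(ii) There is a non-trivial normal subgroup $A$ of $G$ that is pro-$p$, pro-$p'$ or semisimple, and $A$ is open. It is not pro-$p'$, since the $p$-Sylow subgroups are infinite. It is not semisimple, since every component of a profinite group lies in a finite normal subgroup (\cite{Rei}, Lemma 2.2). So $A$ is pro-$p$.

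(iii) Note that $G$ is not discrete. We use two facts about non-discrete, compactly generated, topologically simple groups of this kind (\cite{CRW}, \S1.2 and \S1.6). No non-trivial element has open centraliser. If a non-trivial compact subgroup with open normaliser is pro-$\sigma$ for a set of primes $\sigma$, then every compact open subgroup is virtually pro-$\sigma$.

Let $U$ be a compact open subgroup, and take $1\ne A\unlhd U$ that is pro-$p$, pro-$p'$ or semisimple. By the first fact, $U$ has no non-trivial finite normal subgroup, so $A$ is not semisimple. Since $U$ has an infinite pro-$p$ subgroup, the second fact shows that $A$ is not pro-$p'$. So $A$ is pro-$p$, and the second fact shows that $U$ is virtually pro-$p$.
\end{proof}

\begin{rem}
We do not know the best bound in Theorem~\ref{secthm}. It is at least logarithmic in $n$: iterated wreath products of $C_p$ and $C_q$, for a prime $q\ne p$, give groups of $p$-length $m$ whose $p$-Sylow subgroups have derived length at most $m$, whereas $\UT_n(p)$ has derived length $\lceil\log_2n\rceil$. For the exponent and the derived length, the classical bounds are numerically better than those obtained from Theorem~\ref{secthm}. A positive answer to the following would recover them up to a constant factor.
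\end{rem}

\begin{que}
Is there a constant $c$ such that every finite group $G$ with $\ell_p(G)\ge cn$ involves the $n$-fold iterated wreath product of $C_p$ acting on $p^n$ points?
\end{que}

\begin{thebibliography}{99}

\bibitem{BL} Y. Barnea and M. Larsen, A non-abelian free pro-$p$ group is not linear over a local field, J. Algebra 214 (1999), 338--341.

\bibitem{BG} T. R. Berger and F. Gross, $2$-length and the derived length of a Sylow $2$-subgroup, Proc. London Math. Soc. (3) 34 (1977), 520--534.

\bibitem{Bry} E. G. Bryukhanova, Connection between the $2$-length and the derived length of a Sylow $2$-subgroup of a finite solvable group, Math. Notes 29 (1981), 85--90.

\bibitem{CRW} P.-E. Caprace, C. D. Reid and G. A. Willis, Locally normal subgroups of totally disconnected groups. Part II: Compactly generated simple groups, Forum Math. Sigma 5 (2017); arXiv:1401.3142.

\bibitem{FLP} F. Fumagalli, F. Leinen and O. Puglisi, An upper bound for the nonsolvable length of a finite group in terms of its shortest law, arXiv:2101.09119.

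\bibitem{Glu} D. Gluck, Trivial set-stabilizers in finite permutation groups, Canad. J. Math. 35 (1983), 59--67.

\bibitem{GSS} J. Gonz\'alez-S\'anchez and F. Spagnuolo, A bound on the $p$-length of $p$-solvable groups, arXiv:1311.6665.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, The classification of the finite simple groups, Number 3, American Mathematical Society, 1998.

\bibitem{HH} P. Hall and G. Higman, On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem, Proc. London Math. Soc. (3) 6 (1956), 1--42.

\bibitem{Hup} B. Huppert, Endliche Gruppen I, Springer, 1967.

\bibitem{Khu} E. I. Khukhro, Problems of bounding the $p$-length and Fitting height of finite soluble groups, J. Sib. Fed. Univ. Math. Phys. 6 (2013), 462--478.

\bibitem{Kou} E. I. Khukhro and V. D. Mazurov (eds.), Unsolved problems in group theory: the Kourovka Notebook, arXiv:1401.0300.

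\bibitem{KS} E. I. Khukhro and P. Shumyatsky, Nonsoluble and non-$p$-soluble length of finite groups, Israel J. Math. 207 (2015), 507--525.

\bibitem{ReiF} C. D. Reid, The generalised Fitting subgroup of a profinite group, arXiv:0904.0424.

\bibitem{Rei} C. D. Reid, The number of profinite groups with a specified Sylow subgroup, arXiv:1301.2112.

\bibitem{RZ} L. Ribes and P. Zalesskii, Profinite groups, second edition, Springer, 2010.

\bibitem{Sup} D. A. Suprunenko, Matrix groups, American Mathematical Society, 1976.

\bibitem{Wil} J. S. Wilson, On the structure of compact torsion groups, Monatsh. Math. 96 (1983), 57--66.

\end{thebibliography}

\end{document}
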